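# Finitely many attractors for volume hyperbolic diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider diffeomorphisms whose chain recurrence classes, apart from the sinks, have a dominated splitting with a volume expanding last bundle. No vector is required to be uniformly expanded or uniformly contracted. We prove that an arbitrarily small $C^1$-perturbation of such a diffeomorphism has finitely many classes that attract Lebesgue almost every orbit. After a further perturbation, the stable manifolds of finitely many periodic orbits are dense, robustly in a high regularity topology. It follows that in dimension three the Newhouse phenomenon is the only possible obstruction to the $C^1$-density of diffeomorphisms with finitely many attractors.

## 1. Introduction

The central conjecture in Palis' program [P] asserts that every dynamical system is approximated by one with finitely many attractors whose basins have full measure. Following Conley, the global dynamics of a diffeomorphism is organized in chain recurrence classes. The stabilization of heterodimensional cycles by Bonatti, Díaz, and Kiriki [BDK], extended to higher regularity by Li and Turaev [LT], explains when two given classes can be robustly merged. Palis' conjecture asks for control of all the attracting classes at once.

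Two results motivate this paper.

**Motivation I** ([BDP, ABC1]). *For a $C^1$-generic diffeomorphism, a chain recurrence class with no dominated splitting lies in the closure of the set of sinks and sources.*

Domination is thus the structure available away from the Newhouse phenomenon. It allows homoclinic tangencies, robust heterodimensional cycles, and zero Lyapunov exponents, and it does not provide unstable manifolds of uniform size.

**Motivation II** ([CPS]). *Among the partially hyperbolic diffeomorphisms with one-dimensional center, a $C^1$-open and dense subset has finitely many quasi-attractors. In dimension three and far from homoclinic tangencies, there is an open and dense set of diffeomorphisms that either have finitely many quasi-attractors or are limits of diffeomorphisms with infinitely many sinks.*

These results, as well as the dichotomy between robust transitivity and trapping regions in [CP], rely on strong stable and unstable laminations and on a one-dimensional center. Our goal is to do without these three ingredients.

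In what follows $M$ is a closed manifold of dimension $d\ge2$.

**Definition 1.1** (Attractors).

- A *quasi-attractor* of $g$ is a chain recurrence class having a basis of open neighborhoods $W$ with $g(\overline W)\subset W$.
- The diffeomorphism $g$ has *finitely many attractors* if there are finitely many chain recurrence classes such that the $\omega$-limit set of Lebesgue almost every point is contained in one of them.

In the second case every quasi-attractor is one of these classes.

**Theorem 1.** *Every diffeomorphism of a closed three-dimensional manifold is $C^1$-approximated either by diffeomorphisms with infinitely many sinks or sources, or by diffeomorphisms with finitely many attractors.*

### 1.1. Expansion of volume

Theorem 1 follows from a result that holds in every dimension.

**Definition 1.2** (Weak expansion). A compact invariant set is *weakly expanding* if it has a dominated splitting $E\oplus F$, with $F\ne0$ and $E$ possibly trivial, such that the volume in $F$ is uniformly expanded. A diffeomorphism is *weakly expanding* if each of its chain recurrence classes is a hyperbolic sink or is weakly expanding.

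This is one half of the volume hyperbolicity of [BDP]. It holds when there is a global strong unstable bundle and for robustly transitive diffeomorphisms. The wild attractors of Turaev and Shilnikov [TS] expand volume in this way.

**Theorem 2.** *Let $f$ be weakly expanding and let $\mathcal U$ be a $C^1$-neighborhood of $f$. The following holds for every large $r\in\mathbb N$.*

**(A)** *There is a $C^r$-diffeomorphism in $\mathcal U$ with finitely many attractors.*

**(B)** *There are a non-empty $C^r$-open set $\mathcal V\subset\mathcal U$ and a finite set $\mathcal P_g$ of hyperbolic periodic orbits, depending continuously on $g\in\mathcal V$, such that $W^s(\mathcal P_g,g)$ is dense in $M$ for every $g\in\mathcal V$.*

**Corollary 1.** *For $g\in\mathcal V$, every quasi-attractor contains an orbit of $\mathcal P_g$. The points converging to the chain recurrence classes of these orbits form a residual subset of $M$.*

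These statements do not give the full conjecture. They say nothing about the regions where infinitely many sinks are generic. Our attractors are chain recurrence classes, and we do not construct physical measures. The perturbations are small only in the $C^1$-topology, while the robustness in (B) is proved only in the $C^r$-topology.

## 2. Ingredients of the proofs

### 2.1. Growth of the derivative

Let $f$ be weakly expanding. Domination and volume expansion extend to neighborhoods, so $f$ has finitely many sinks. By Conley's theory, the rest of its chain recurrent set is a finite disjoint union of weakly expanding sets.

After shrinking $\mathcal U$, we obtain compact sets $U\subset\operatorname{int}U'$ and constants $\lambda>0$, $n_0$, and $L\ge2$ such that every $g\in\mathcal U$ has the following properties:

- $\|Dg^{\pm1}\|\le L$;
- every forward orbit either converges to the continuation of a sink of $f$ or eventually stays in $U$;
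- whenever $n\ge n_0$ and $x,\dots,g^n(x)\in U'$,
$$\|Dg^n(x)\|\ge e^{4\lambda n}.\tag{2.1}$$

Nothing else will be used. Fix $r\ge 3+2\log L/\lambda$.

By Yomdin's quantitative Kupka–Smale theorem [Y1], we can replace $f$ by a $C^r$-diffeomorphism in $\mathcal U$ whose periodic points are hyperbolic and for which there are $K$ and $\alpha\ge1$ such that
$$\|(Df^n(p)-I)^{-1}\|\le \exp(Kn^\alpha)\qquad\text{if } f^n(p)=p.\tag{2.2}$$

### 2.2. Stations and long arcs

We perturb $f$ along many tiny, well separated orbit segments, whose initial points we call *stations*. Global perturbations with sparse supports appear in [DW, CPS], where the supports are placed along invariant laminations. Having no lamination, we place them at random, so that every long polynomial arc meets a station.

At a station we rotate the derivative and separate its singular values. This follows the idea of Millionshchikov's rotation method [M]. As a result, an arc crossing a station has an iterate crossing another one. A counting argument in the spirit of Yomdin's reparametrizations [Y2] shows that the arcs which never cross a station grow too slowly to be compatible with (2.1).

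### 2.3. Affine models and neutral directions

The transitions between stations can be made affine and triangular. They play the role of the simple cycles in [BD, BDK], and we also study them through a quotient iterated function system. Neutral directions are the main difficulty. We handle them by forcing the multipliers into a discrete group and choosing the translations generically.

### 2.4. Organization of the paper

Stations are built in Section 3, and the arcs crossing them are studied in Section 4. Section 5 contains the affine model and the proof of (A) in Theorem 2. Item (B) is proved in Section 6. Theorem 1 and Corollary 1 are deduced in Section 7.

## 3. Stations

Fix $\varepsilon>0$ small with respect to $\mathcal U$ and let $\gamma=\log(100d)$. The main parameter is a large integer $N$. Set
$$\rho=\frac{L^{-N}}{100d},\qquad \theta=e^{-\sqrt N},\qquad \delta=\frac{\theta}{100},\qquad \tau=C_*N,\qquad T=\tau+N,$$
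$$R=\exp(N^{\alpha+2}),\qquad R'=e^NR,\qquad n_1=\Big\lceil \frac{2\log R}{\lambda}\Big\rceil .$$

In Sections 3 and 4, the letters $c,C$ denote positive constants independent of $N$ and $C_*$. We choose first the integer $C_*$ large, then $N$ large, and finally a scale $\eta>0$ small.

### 3.1. Designs

Write $\sigma_1\ge\dots\ge\sigma_d$ for the singular values of a linear map.

**Lemma 3.1.** *Let $B,B'$ be invertible linear maps such that $B'B$ has simple singular values. There is $H$ with $\|H-I\|<\varepsilon$ such that each ratio $\sigma_i/\sigma_{i+1}$ for $B'HB$ is $e^c$ times the same ratio for $B'B$. Here $c>0$ depends only on $\varepsilon$ and $d$.*

*Proof.* Put $A=B'HB$ and let $u_1,\dots,u_d$ be its right singular vectors. Let $X(H)$ be the symmetric map which preserves the flag spanned by $HBu_1,\dots,HBu_d$ and acts on its $i$-th quotient by $-i$. Solve $\dot H=X(H)H$ with $H(0)=I$.

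Then $\dot A=AY$, where $Y$ is triangular in the basis $(u_i)$ with diagonal entries $-i$. Hence $\frac{d}{dt}\log\sigma_i=-i$, and the singular values remain simple. Since $\|X\|=d$, we have $\|H(t)-I\|\le e^{dt}-1$. Take $t=c$ small. ∎

By a *frame* we mean an orthonormal basis. Let
$$U''=\{x: f^j(x)\in U'\text{ for }0\le j\le n_1\}.$$
Given automorphisms $H_j$ of $T_{f^j(x)}M$, with $H_j=I$ for $j\ge N$, write
$$A_j=Df(f^{j-1}x)\,H_{j-1}\cdots Df(fx)\,H_1\,Df(x).$$

**Lemma 3.2.** *Let $x\in U''$ and let $e$ be a frame at $x$. There are $n\in(2T,n_1]$, maps $H_1,\dots,H_{N-1}$ that are $\varepsilon$-close to the identity, and a frame $\bar e$ that is $\varepsilon/4$-close to $e$, with the following properties. Here $u,u'$ are any unit vectors within angle $2\delta$ of $\bar e_1$.*

**(D1)** *$|A_nu|>R^3$ and, for $0\le j\le n$,*
$$|A_ju|<2|A_ju'|,\qquad e^{\lambda j-CN}<|A_ju|<e^{CN-\lambda(n-j)}|A_nu|.$$

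**(D2)** *$\angle(A_nu,A_n\bar e_1)\le\angle(u,\bar e_1)/100$.*

**(D3)** *Let $e^+$ be the Gram–Schmidt orthonormalization of $A_n\bar e$. The matrix of $A_n$ in the frames $\bar e,e^+$ is upper triangular, and its diagonal entries $a_i>0$ satisfy $a_i>e^{\gamma+1}a_{i+1}$.*

*These properties persist under small changes of the data.*

*Proof.* Let $b_j=\|Df^j(x)\|$ and choose $n\le n_1$ maximizing $b_ne^{-\lambda n}$. By (2.1), $b_n\ge e^{3\lambda n_1}\ge R^6$, so $n>2T$. Also $b_j\le e^{-\lambda(n-j)}b_n$ for $j\le n$.

Choose $H_1$ so that $A_n$ has simple singular values. Then choose $H_2,\dots,H_{N-1}$ successively by Lemma 3.1. We get $\sigma_i(A_n)/\sigma_{i+1}(A_n)\ge e^{cN}$. Moreover $e^{-CN}\le\|A_j\|/b_j\le e^{CN}$.

We now choose $\bar e$ such that, for all $j\le n$ and $k\le d$,
$$|A_j\bar e_1|\ge\theta\|A_j\|,\qquad |A_n\bar e_1\wedge\dots\wedge A_n\bar e_k|\ge\theta\,\|{\wedge^k}A_n\|.$$
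Each condition excludes a set of frames of Haar measure at most $C\theta^c$. Since $n_1\theta^c\to0$ as $N\to\infty$, such a frame exists near $e$.

The first inequalities give (D1). The second ones give $a_i/a_{i+1}\ge\theta^2\sigma_i/\sigma_{i+1}$, hence (D3). Finally, the angles in (D2) are multiplied by at most $C\theta^{-2}\sigma_2/\sigma_1$. All these estimates hold with room to spare. ∎

At each $x\in U''$ apply the lemma to a finite $\varepsilon/8$-dense set of frames, and extend the data continuously to a neighborhood of $x$. Take a finite refinement of this open cover of $U''$ with multiplicity at most $d+1$.

We obtain finitely many *designs*. A design consists of an open domain $W$, a time $n$, and continuous fields $H_j$ and $\bar e$ satisfying (D1)–(D3). It has an *output* frame field $e^+$, defined on $f^n(W)$. Fix compact subsets $W'$ of the domains that still cover $U''$.

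A *type* is either one of these output fields or a member of an auxiliary finite family of local continuous frame fields. We choose the auxiliary family so that every unit vector is within angle $\delta/20$ of the first vector of one of its fields. At each point, the number of types that are defined is at most
$$Cn_1+C\delta^{-d}\le e^N.$$

### 3.2. Placing the stations

From now on we multiply the metric by $1/\eta$ and work in exponential charts. On balls of bounded radius, a bounded iterate of $f$ is $C^r$-close to an affine map, the changes of chart are close to isometries, and continuous fields are almost constant. These errors tend to zero with $\eta$, and we omit them.

An *arc* is a $C^r$-map $\sigma\colon[0,1]\to M$. Sub-arcs are always reparametrized affinely by $[0,1]$. An arc is *flat* if $\|D^r\sigma\|\le\rho/100$. A flat arc is $\rho/100$-close in $C^1$ to its Taylor polynomial of degree $r-1$. All flat arcs considered below have length bounded independently of $\eta$.

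**Proposition 3.3.** *For small $\eta$ there is a finite set of points, called stations, each endowed with a type defined at that point, satisfying the conditions below. We call the closed balls $B(f^iv,1)$, for $v$ a station and $0\le i<N$, the supports.*

**(S1)** *$d(f^iv,f^jw)>10L^T$ for $0\le i,j\le T$ and $(v,i)\ne(w,j)$.*

**(S2)** *If a flat arc has diameter at least $R$ and a type is defined on its $1$-neighborhood, then a station of that type lies within $\rho/10$ of the arc.*

**(S3)** *A flat arc of length $\ell$ meets at most $J(1+\ell/R)$ supports, where $J=e^{CN}$.*

*Proof.* Take a maximal $\rho/100$-separated set $X\subset M$. Two points of $X$, possibly equal, are *in conflict* if they violate (S1). Each point is in conflict with at most $D=e^{CT}$ points.

Mark the points of $X$ independently with probability $e^{2N}/R$. Give each marked point a type chosen uniformly among those defined there. The stations are the marked points that are in conflict with no marked point, including themselves. Thus (S1) holds.

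A point in conflict with itself satisfies $d(x,f^jx)\le10L^{2T}$ for some $1\le j\le T$. By (2.2), it lies within $\exp(N^{\alpha+1})$ of a periodic point of period at most $T$. These periodic points are arbitrarily far apart for small $\eta$. Hence a ball of radius $3R$ contains fewer than $R/2$ points in conflict with themselves.

Near each point of $X$ take a $\rho/100$-dense family of at most $R^C$ polynomial arcs of degree less than $r$ and diameter at most $2R$. We associate two kinds of bad events to such an arc.

The first is that more than $e^{C'N}$ marked points lie within $3L^N$ of the arc. That neighborhood contains at most $e^{CN}R$ points of $X$. For a suitable constant $C'$, Chernoff's inequality bounds the probability by $\exp(-ce^N)$.

The second concerns an arc of diameter at least $R-1$ and a type defined on its $1/2$-neighborhood. The event is that no station of this type lies within $\rho/100$ of the arc.

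There are at least $R/2$ candidates in $X$ that are not in conflict with themselves. Examine them one at a time. On finding a marked one, reveal its type and the marks of all points in conflict with it. Then discard the candidates at distance at most two from it in the conflict graph. Call this a round.

Stop after $\lfloor e^{2N}/8\rfloor$ rounds. At most $e^{2N}(D+1)^2<R/4$ candidates are discarded, so all these rounds take place except with probability $\exp(-ce^{2N})$. Given the past, each round finds a station of the required type with probability at least
$$e^{-N}(1-De^{2N}/R)\ge e^{-N}/2.$$
So this event also has probability at most $\exp(-ce^N)$.

Each bad event shares random variables with at most $R^C$ others, and $R^C\exp(-ce^N)\to0$. By the local lemma [EL], with positive probability no bad event occurs. This gives (S2).

For (S3), pull the arc back by $f^{-i}$, $0\le i<N$, and cut each preimage into at most $CL^N(1+\ell/R)$ arcs of length at most $R$. Then use the absence of events of the first kind. ∎

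### 3.3. The perturbation

Let $e(v)$ be the frame given by the type of the station $v$. The *box coordinates* $(x_1,\dots,x_d)$ at $v$ are the exponential coordinates along $\rho e_1(v),\dots,\rho e_d(v)$. We use the maximum norm in these coordinates and put $Q_v=[-3,3]^d$.

A station in $U''$ is *active*. The other stations are *exits*.

For an active station $v$, choose a design with $v\in W'$ and with $\bar e(v)$ at distance less than $\varepsilon/2$ from $e(v)$. Denote its time by $n(v)$. Define $H_0$ by $H_0e_i(v)=c_i\bar e_i(v)$, where $c_i\in[1,1+\varepsilon/4]$ is chosen so that
$$\chi_i(v):=\log(c_ia_i)\in\log(1+\varepsilon/4)\,\mathbb Z.\tag{3.1}$$
By (D1) and (D3),
$$\chi_1(v)\ge\gamma,\qquad \chi_i(v)\ge\chi_{i+1}(v)+\gamma.\tag{3.2}$$

Fix a bump function $b$ equal to $1$ on $B(0,1/4)$ and supported in $B(0,1/2)$. In the chart at $f^iv$, for $v$ active and $0\le i<N$, let
$$h(x)=x+b(x)(H_i-I)x.$$
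Let $h$ be the identity elsewhere and put $\hat g=f\circ h$. Then $\hat g\in\mathcal U$, and its derivatives of orders $1,\dots,r$ in the rescaled charts are bounded by $C$. By the choice of $\rho$, the first $N$ iterates of the box $[-4,4]^d$ at $v$ stay where $h$ is linear.

A diffeomorphism is *admissible* if it belongs to $\mathcal U$ and to a small $C^r$-ball around $\hat g$, measured in the rescaled charts. The estimates of Section 4 involve at most $n_1$ iterates and have room to spare. Hence the radius of this ball can be chosen independently of $\eta$.

For admissible $g$ and small $\eta$, every point in the box of an exit has a forward iterate outside $U$.

## 4. Crossing arcs

In this section $g$ is admissible.

**Definition 4.1** (Crossing arcs). An arc $\sigma$ *crosses* the station $v$ if:

- it lies in $[-2,2]^d\subset Q_v$ and joins $\{x_1\le-1\}$ to $\{x_1\ge1\}$;
- its tangent lines are within angle $\delta$ of the $x_1$-axis;
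- $\|D^r\sigma\|\le R^{-r}$.

It crosses *centrally* if it joins $\{x_1=-3/2\}$ to $\{x_1=3/2\}$ within distance $1/4$ of that axis, and the last two conditions hold with $\delta/2$ and $R^{-r}/2$.

**Lemma 4.2.** *A flat arc of length at least $R'$ has a sub-arc that crosses a station centrally. If a type is defined near the arc and its first vector is within angle $\delta/10$ of all the tangents, then the station can be taken of this type.*

*Proof.* Apply Markov's inequality to the Taylor polynomial near a point of maximal speed. On a parameter interval of length $c\delta$, the velocity is constant up to a relative error $\delta/10$, and the speed is at least $R'/2$. This sub-arc has diameter larger than $3R$.

Apply (S2) to its middle third, with the given type or with a suitable auxiliary one. The part with $|x_1|\le3/2$ has parameter length at most $C/R'$. This gives the bound on its $r$-th derivative. ∎

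We will use twice the following consequence of (S1):
$$f^{-j}(Q_w)\text{ meets no support if }1\le j\le\tau.\tag{4.1}$$
Indeed, if it met $B(f^iv,1)$, then $d(f^{i+j}v,w)\le L^\tau+1$ with $1\le i+j\le T$.

### 4.1. From one station to the next

**Proposition 4.3.** *Let $\sigma$ cross an active station $v$ and let $n=n(v)$. There is a sub-arc $\sigma'\subset\{|x_1|\le1/2\}$ such that:*

1. *$g^n\sigma'$ crosses centrally a station whose type is the output of the design of $v$;*
2. *for $N\le j<n$, the arc $g^j\sigma'$ is at distance larger than $3/4$ from the centers of the supports.*

We call $g^n\sigma'$ a *successor* of $\sigma$.

*Proof.* Let $\sigma_0$ be the part of $\sigma$ in $\{|x_1|\le1/2\}$. For $N\le j\le n$ put $\sigma_j=f^{j-N}\hat g^N\sigma_0$, and let $\ell_j$ be its length. These arcs are flat, because $L^{n_1}R^{-r}\le LR^{-3}$. By (D1),
$$\ell_j\ge e^{\lambda j-CN},\qquad \ell_j\le e^{CN-\lambda(n-j)}\ell_n,\qquad \ell_n\ge R^2.$$

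By (S1), $\sigma_j$ meets no support for $N\le j\le T$. For $T<j\le n-\tau$ it meets at most $J(1+\ell_j/R)$ supports. All chords of $\sigma_0$ are stretched by comparable factors, again by (D1). So the points sent into one support lie in a sub-arc of $\sigma_0$ of relative length at most $C/\ell_j$.

Remove all these sub-arcs. If $C_*$ is large, their total relative length is at most
$$CJ\sum_{T<j\le n}\Big(\frac1{\ell_j}+\frac1R\Big)<\frac14,$$
and their number is at most
$$Jn+Je^{CN-\lambda\tau}\frac{\ell_n}{R}<\frac{\ell_n}{20R'}.$$
Hence some remaining sub-arc has an image in $\sigma_n$ of length at least $R'$.

By (D2), Lemma 4.2 applies to this image with the output type. By (4.1), the resulting sub-arc also avoids the supports during the last $\tau$ iterates. Along its orbit $\hat g$ therefore coincides with $f$ from time $N$ on. This proves the statement for $\hat g$, and so for every admissible $g$. ∎

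### 4.2. Arcs that do not cross

**Proposition 4.4.** *Let $\sigma$ be a flat arc of length at most $2R'$. Then either $g^j\sigma$ has a crossing sub-arc for some $0\le j\le\tau$, or $g^\tau\sigma$ can be cut into at most $e^{2\lambda\tau}$ flat arcs of length at most $2R'$.*

*Proof.* Cut $\sigma$ into $CL^{\tau/r}$ pieces whose first $\tau$ iterates by $f$ are flat with room to spare. Let $\beta$ be one of them.

Suppose that some $f^j\beta$, $j\le\tau$, has length at least $R'$. By Lemma 4.2 it has a centrally crossing sub-arc. By (4.1), the previous $j$ iterates of this sub-arc avoid the supports. So the first alternative holds.

Otherwise, by (S3), the arcs $f^j\beta$ meet at most $e^{CN}$ supports in total. For each such meeting, cut $\beta$ at the parameters where the Taylor polynomial of $f^j\beta$ enters or leaves the concentric ball of radius $3/4$. This produces at most $e^{CN}$ pieces. Each iterate of a piece either lies in a support or stays at distance larger than $2/3$ from all the centers.

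If no iterate of a piece lies in a support, its image by $g^\tau$ is already as required.

For any other piece, consider the first iterate lying in a support, say of the station $v$. Up to that time $g$ acts on it as $f$ does, with a negligible error. This iterate is a flat arc of bounded diameter, so its derivatives of orders $1,\dots,r$ are bounded by $C$. We keep such a bound during the at most $N$ passages through the supports of $v$, cutting into $C$ pieces at each passage.

By (S1), no support of another station is met before time $\tau$. The remaining iterates multiply the derivatives by at most $2L^\tau$. Cutting into $C(L^\tau/\rho)^{1/r}$ pieces restores flatness.

The total number of pieces is at most
$$e^{CN}L^{2\tau/r}\le e^{CN+\lambda\tau}\le e^{2\lambda\tau},$$
provided that $C_*$ is large. ∎

**Corollary 4.5.** *Every non-empty open set $V\subset U$ with $g(V)\subset V$ contains a crossing arc.*

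*Proof.* Otherwise Proposition 4.4 applies repeatedly to every short segment $\sigma\subset V$. It bounds the length of $g^n\sigma$ by $2R'e^{2\lambda n}$ for $n\in\tau\mathbb N$. Integrating over the coordinate segments of a small cube in $V$, we find that the integral of $\|Dg^n\|$ over the cube is $O(e^{2\lambda n})$. This contradicts (2.1). ∎

## 5. The affine model. Proof of (A) in Theorem 2

### 5.1. Construction of the model

For an active station $v$, let $\Phi_v=f^{n(v)-N}\hat g^N$ on $[-4,4]^d$. Write $v\to w$ if $w$ has the output type of $v$ and
$$H_{vw}=Q_v\cap\Phi_v^{-1}(Q_w)\ne\emptyset.$$
As $\eta\to0$, the map $\Phi_v$, read in the box coordinates of $v$ and $w$, approaches an affine map $\Phi_{vw}$. Its linear part is upper triangular with diagonal entries $e^{\chi_i(v)}$.

A *word* is a sequence $v_0\to\dots\to v_n$. It is *closed* if $v_n=v_0$. We associate to it the composition of the corresponding affine maps and the sums
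$$S_i=\sum_{j<n}\chi_i(v_j).$$
By triangularity, a word induces an affine map on the coordinates $(x_i,\dots,x_d)$.

Add to all the $\Phi_{vw}$ a common small translation $(t_1,\dots,t_d)$ such that:

**(G)** *If a non-trivial closed word has $S_i=0$, then its induced map on $(x_i,\dots,x_d)$ has no fixed point.*

This is possible. For such a word, the coordinates after $x_i$ have a unique fixed point, which does not depend on $t_i$. Over this point, $x_i$ is translated by a strictly increasing function of $t_i$, since the diagonal entries are positive. So we can choose $t_d,\dots,t_1$ successively outside countable sets.

For fixed $v$, the sets $H_{vw}$ are at mutual distance at least $L^{-n_1}$, a bound independent of $\eta$. Hence there is a diffeomorphism $h_0$, supported in the boxes $[-4,4]^d$, that equals $\Phi_v^{-1}\circ\Phi_{vw}$ near each $H_{vw}$. For small $\eta$ and $t$ it is as $C^r$-close to the identity as we wish. Thus
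$$g_0=\hat g\circ h_0$$
is admissible. Replacing $\Phi_{vw}$ by $e^{-s}\Phi_{vw}$ gives admissible maps $g_s$, with $g_s\to g_0$ as $s\to0^+$.

We now fix $\eta$. In the rest of the paper, constants may depend on the whole construction.

Put $G=g_0^{n(v)}$ on $Q_v$. Let $\Omega$ be the compact set of points $x\in\bigcup H_{vw}$ whose iterates $g_0^j(x)$, $N\le j<n(v)$, are at distance at least $3/4$ from the centers of the supports. Then $G=\Phi_{vw}$ on a neighborhood of $\Omega\cap H_{vw}$. The sub-arcs given by Proposition 4.3 for $g_0$ lie in $\Omega$.

We record three properties of the linear part $A$ of a word.

**(T1)** $|A_{ij}|\le Ce^{S_i}$ and $|(A^{-1})_{ij}|\le Ce^{-S_j}$.

**(T2)** If the first $k$ coordinates of $A\xi$ vanish, then $\xi$ and each of its intermediate images have norm at most $C$ times that of their last $d-k$ coordinates.

**(T3)** In a suitable norm, each $\Phi_{vw}$ strictly contracts the small slopes of $k$-planes with respect to the plane of the first $k$ coordinates.

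To get (T1), expand the entries of the product and sum the geometric series given by (3.2). For (T2) and (T3), rescale the coordinates by powers of a small constant, so that the off-diagonal entries become negligible, and use invariant cones.

### 5.2. Finitely many classes

Let $\Gamma$ be the set of points with a full $G$-orbit in $\Omega$.

**Lemma 5.1.** *The set $\Gamma$ meets only finitely many chain recurrence classes of $g_0$.*

*Proof.* Let a class $\mathcal C$ meet $\Gamma$, and take a $G$-invariant probability on $\mathcal C\cap\Gamma$. Let $k\ge1$ be the largest index for which $\chi_k$ has non-negative mean. If $k<d$, let $\varphi$ be a convex combination of $\chi_k$ and $\chi_{k+1}$ with mean zero. If $k=d$, let $\varphi$ be $\chi_d$ minus its mean. We take the probability ergodic.

There is a point $x$ in its support such that, for all $n\ge1$,
$$\sum_{j=0}^{n-1}\varphi(G^jx)\le0\le\sum_{j=1}^{n}\varphi(G^{-j}x).$$
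Otherwise, by compactness, from every point the Birkhoff cocycle could be increased by a definite amount in bounded positive or negative time. Iterating, it would grow linearly along a sequence of times on every orbit, contradicting Birkhoff's theorem.

Let $F_k$ be the plane of the first $k$ coordinates. By (T1), the backward iterates of unit vectors of $F_k$ at $x$ are bounded by $C$. By (T1) and (T2), there is a complement $E_x$, making a uniform angle with $F_k$, whose unit vectors have forward iterates bounded by $C$.

Since $G$ is affine near $\Omega$, the backward orbit of $x+u$, for uniformly small $u\in F_k$, is $G^{-n}x+DG^{-n}u$. Multiply the displacement by a factor that increases slowly from $0$ to $1$. This gives pseudo-orbits with arbitrarily small jumps from $\mathcal C$ to $x+u$. In the same way there are such pseudo-orbits from $x+u$ to $\mathcal C$ for uniformly small $u\in E_x$.

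Suppose that two classes have the same $k$ and that their points $x,x'$ are close. Then $x+F_k$ meets $x'+E_{x'}$, and $x'+F_k$ meets $x+E_x$, within these ranges. So the classes coincide. The lemma follows by compactness. ∎

### 5.3. Almost every orbit

By Section 2.1 and Lemma 5.1, item (A) for $g=g_0$ is a consequence of the next lemma. Recall that every $\omega$-limit set lies in a single chain recurrence class.

**Lemma 5.2.** *Almost every point whose forward $g_0$-orbit stays in $U$ has iterates arbitrarily close to $\Gamma$.*

*Proof.* Fix an open neighborhood $W$ of $\Gamma$, empty if $\Gamma$ is empty. Let $B$ be the set of points whose forward orbit stays in $U\setminus W$, and suppose that $B$ has positive measure.

By (2.1) and the Borel–Cantelli lemma, for each $x\in B$ almost every unit vector $u$ satisfies $|Dg_0^n(x)u|\ge e^{3\lambda n}$ for all large $n$. Call a point of a segment *good* if it lies in $B$ and its tangent vector has this property. By the theorems of Fubini and Lebesgue, there are short flat segments $\sigma$ in which the proportion of good points is arbitrarily close to $1$.

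Subdivide the iterates of $\sigma$ by Proposition 4.4, and stop a parameter interval as soon as the first alternative occurs.

Let $n\in\tau\mathbb N$. The intervals not stopped before time $n$ have images of total length at most $2R'e^{2\lambda n}$. So their points with expansion at least $e^{3\lambda n}$ have measure $O(e^{-\lambda n})$. Therefore almost every good point lies in a stopped interval.

Choose $q$ such that every $G$-orbit segment of length $q$ in $\Omega$ meets $W$. In a stopped interval, start from its crossing arc and take successors, until either an exit is reached or $q$ successors have been taken. The resulting parameter interval is disjoint from $B$.

A flat arc of bounded length has bounded speed, and we have used a bounded number of further iterates to reach an arc of length at least $\rho$. So this parameter interval occupies at least a fixed proportion $c>0$ of the stopped one. The proportion of good points in $\sigma$ is therefore at most $1-c$, a contradiction. ∎

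## 6. Neutral directions. Proof of (B) in Theorem 2

Suppose that (B) fails. For each large $m$, enumerate the hyperbolic periodic orbits of $g_{1/m}$, beginning with the continuations of the sinks of $f$.

There are admissible maps $g_{m,i}$ converging to $g_{1/m}$ in $C^r$ as $i\to\infty$, for which the stable manifolds of the continuations of the first $i$ orbits are not dense. By Section 2.1 and Baire's theorem, for large $i$ there is a non-empty open set $V_{m,i}\subset U$ that is forward invariant by $g_{m,i}$ and disjoint from these stable manifolds.

We will find discs of uniform size and increasing dimension in the sets $V_{m,i}$, and finally reach a contradiction.

### 6.1. Plaques and chains

A *state* is a point $z=(z_2,\dots,z_d)$ in the box of a station. It represents the segment $I(z)=[-1,1]\times\{z\}$. The map $\Phi_{vw}$ induces an affine map $\phi_{vw}$ on states.

By Proposition 4.3, the states with $|z|\le1$ at an active station $v$ are covered by compact sets $O_{vw}$ on which
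$$|\phi_{vw}(z)|\le1/4,\qquad \Phi_{vw}^{-1}\big(I(\phi_{vw}z)\big)\subset\Omega\cap\{|x_1|\le1/2\}.$$

A *$j$-move* is a transition $z\mapsto\phi_{vw}(z)$ with $z$ in the open $j\kappa$-neighborhood of $O_{vw}$. We fix $\kappa$ so small that the following holds for every $j$-move with $j\le2d+3$: the new state has norm less than $1/2$, the preimage of its segment lies in $\{|x_1|<3/4\}$, and $G=\Phi_{vw}$ near this preimage.

We will choose radii $1=\rho_1\gg\rho_2\gg\dots\gg\rho_d$ successively, with $\rho_2<\kappa/10$. The *$k$-plaque* centered at $z$, where $|z|\le1$, is
$$\Pi(z)=\{y: |y_i-z_i|\le\rho_i\text{ for }2\le i\le k,\quad y_i=z_i\text{ for }i>k\}.$$
We identify it with the $k$-disc formed by the segments $I(y)$. We write $a\Pi$ for the set of states obtained by multiplying $\rho_2,\dots,\rho_k$ by $a$.

**Definition 6.1** (Steps, chains, and gains).

- A *$j$-step* from a $k$-plaque $\Pi$ to $\Pi(y^n)$ is a sequence of $j$-moves $y^0,\dots,y^n$ with $y^0$ in the relative interior of $\frac{j}{8d}\Pi$. Its word is required to have $S_k\ge\gamma$, and each of its final segments to have $S_k\ge0$.
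- A *$j$-chain* is a finite succession of $j$-steps.
- If $k<d$, the *gain* of a chain is the sum $S_{k+1}$ of its word. Its *partial gains* are the sums $S_{k+1}$ of the initial segments of that word.

By (T1) and the choice of the radii, the pull-back of $\Pi(y^n)$ along a step lies in $2\Pi(y^l)$ at time $l$, and in $2e^{-\gamma}\Pi(y^0)$ at time $0$. Note that $2e^{-\gamma}<1/(8d)$.

Thus, for $j\le2d+1$, the first plaque of a $j$-chain *covers* the last one: a subset of its interior is mapped onto the last plaque, through the region where $G$ is affine. Moreover, pulling back the last center gives a single sequence of $(j+1)$-moves starting in the interior of $\frac{j+1}{8d}\Pi$. Having a $j$-chain with a given word is an open condition on $\Pi$.

**Definition 6.2** (Limit plaques). A plaque is a *limit plaque* if, for every $C^1$-neighborhood of it, there are infinitely many $m$ such that, for infinitely many $i$, the set $V_{m,i}$ contains a disc in that neighborhood.

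Limit $k$-plaques form a compact set. They lie at active stations, since $V_{m,i}\subset U$. By the covering property, a chain starting at a limit plaque ends at a limit plaque.

By compactness, for large $m$ and for $i$ large with respect to $m$, a plaque sufficiently close to a disc in $V_{m,i}$ is as close as we wish to a limit plaque.

We prove by induction on $k$:

**(I$_k$)** *There are limit $k$-plaques, and each of them has a $(2k-1)$-step.*

For $k=1$, Corollary 4.5 and Proposition 4.3 give an infinite sequence of successive crossing arcs in $V_{m,i}$. By (D2), their slopes eventually fall below a bound that tends to zero as $g_{m,i}\to g_0$. So limit $1$-plaques exist. Each of them has a $1$-move, and this move is a step by (3.2).

### 6.2. Loops and periodic points

Fix a $k$-plaque $\Pi$. For $t\in\mathbb R^{d-k}$, let $\Pi_t$ be its translate in the last $d-k$ coordinates. A closed word $a$ based at the station of $\Pi$ induces an affine map $\psi_a$ in the variable $t$.

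**Lemma 6.3.** *For each $M_0\ge0$ there is $\nu>0$, independent of $\Pi$, with the following property. Consider a $j$-chain $a$, $j\le2k$, with partial gains at most $M_0$, whose first and last centers are within $2\nu$ of the center of $\Pi$. Let $|t|\le4\nu$. Then $\Pi_t$ covers $\Pi_{\psi_a(t)}$ along $a$, with preimage in $\frac34\Pi_t$.*

*Moreover, the same word gives a $(j+1)$-chain from $\Pi_t$, or from any translate of it by at most $2\nu$ in the coordinates $2,\dots,k$, to such a translate of $\Pi_{\psi_a(t)}$.*

We call such a chain a *loop* at $\Pi$. For $k=d$ the condition on gains is void.

*Proof.* Change the last $d-k$ coordinates of the initial state to those of $\Pi_t$, and let them evolve along the word. In each step keep the coordinates $2,\dots,k$ of the final state unchanged. By (T1) and (T2), every state moves by at most $Ce^{M_0}\nu$. For small $\nu$ this is less than all the margins. ∎

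Write $t=(t_1,t')$, where $t_1$ corresponds to $x_{k+1}$. A loop is *non-expanding* if its gain is at most zero and $\psi_a$ contracts $t'$ by a factor at most $1/2$. By (T1) and (3.2), the second condition follows from the first one for long words.

**Lemma 6.4.** *Consider finitely many non-expanding loops at $\Pi$. Suppose there is a compact neighborhood $Y\subset\{|t|\le3\nu\}$ of $0$ such that each point of $Y$ is sent into $\operatorname{int}Y$ by one of these loops. Then $\Pi$ is not a limit plaque.*

*Proof.* For small $s>0$, the coverings and the hypothesis on $Y$ persist for $g_s$. Now every loop also contracts $t_1$ strictly. The linear parts of all compositions of the $\psi_a$ are bounded by a constant $C'$ independent of $s$. For fixed $s$, they tend to zero as the number of factors grows.

Choose a sequence of loops that keeps the orbit of $0$ in $Y$. Take two distant times at which this orbit is at very close points. From the first of these times on, repeat periodically the block of loops between them. The block is a strong contraction. So the new orbit of $0$ stays within $\nu/2$ of $Y$ and converges to a periodic orbit. All points with $|t|\le\nu/(2C')$ stay in $\{|t|\le4\nu\}$ and converge to the same orbit.

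The plaque over a point of this orbit covers itself. It therefore contains a periodic point $P$ of $g_s$. This point is hyperbolic of unstable dimension $k$, since for small $s$ each loop still expands the first $k$ diagonal directions.

For $|t|\le\nu/(2C')$, there is a unique point of $\Pi_t$ that follows the chosen itinerary, and it lies in $\frac34\Pi_t\cap\{|x_1|\le3/4\}$. These points form an affine disc in the stable manifold of the orbit of $P$.

This disc is a graph over a ball independent of $s$, and it stays away from the boundaries of the plaques. Hence it meets every disc in a fixed small $C^1$-neighborhood of $\Pi$, and so does its continuation for maps close enough to $g_s$. For large $m$ and then large $i$, the set $V_{m,i}$ cannot contain such a disc. ∎

### 6.3. Existence of positive gains

The next proposition is the main step of the induction.

**Proposition 6.5.** *Assume (I$_k$) with $k<d$. Every limit $k$-plaque has a $2k$-chain with positive gain.*

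*Proof.* In this proof, "chain" means $2k$-chain unless stated otherwise. For a limit plaque $\Pi$, let $\Theta(\Pi)\in[0,\infty]$ be the supremum of the gains of its chains, including the empty one. We use three facts.

1. *Partial gains of chains from $\Pi$ are at most $\Theta(\Pi)$.* Indeed, cut the chain where the partial gain is maximal. The non-empty final segments of the truncated step have $S_{k+1}\ge0$, hence $S_k\ge\gamma$. So it is still a step.
2. *If $\Theta(\Pi)<\infty$, then the supremum is attained,* by (3.1). An optimal chain ends in $\mathcal S=\{\Theta=0\}$.
3. *If $\Theta(\Pi)<\infty$, then $\Theta\ge\Theta(\Pi)$ near $\Pi$, and $\mathcal S$ is compact.* Both follow from the openness of chains.

Suppose that $\mathcal S\ne\emptyset$. Let $D(\Pi)$ be the closure of the set of ends of chains from $\Pi$. By openness, $\Pi'\in D(\Pi)$ implies $D(\Pi')\subset D(\Pi)$. By Zorn's lemma there is $\Pi^0\in\mathcal S$ with $D(\Pi^0)\cap\mathcal S$ minimal. The end of any chain from $\Pi^0$ has finite $\Theta$, so it leads to $\mathcal S$. Hence
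$$D(\Pi')=D(\Pi^0)\quad\text{for every end }\Pi'\text{ of a chain from }\Pi^0.\tag{6.1}$$

By (I$_k$) and compactness, there is an infinite succession $\Pi^0,\Pi^1,\dots$ of $(2k-1)$-steps of bounded length. Let $s_l\le0$ be the gain accumulated up to $\Pi^l$. We distinguish two cases.

*Case 1: $s_l\to-\infty$.* Infinitely many $l$ satisfy $s_l\ge s_{l'}$ for all $l'>l$. The partial gains counted from these times are bounded by one constant $M_0$.

Choose two such times $l<l'$ with $\Pi^l$ and $\Pi^{l'}$ very close and $s_{l'}-s_l$ very negative. The chain between them is a loop $a$ at $\Pi^l$. By (T1), $\psi_a$ is a strong contraction, and it almost fixes $0$. Lemma 6.4 with $Y=\{|t|\le\nu\}$ gives a contradiction.

*Case 2: $s_*=\limsup s_l$ is finite.* By (3.1), $s_l=s_*$ for infinitely many $l$. At these times $\Theta(\Pi^l)\le M_0:=-s_*$. Let $\nu$ be given by Lemma 6.3 and take $\beta\ll\nu$.

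Choose two such times $l<l'$, with $l$ and $l'-l$ large, whose centers are $\beta$-close. The chain between them is a non-expanding loop $a$ at $\Pi=\Pi^l$. Its gain is zero, so
$$\psi_a(t_1,t')=\big(t_1+\langle u,t'\rangle+b_1,\;Bt'+b'\big),$$
where $|u|\le C$, $\|B\|\le1/2$, and $|b_1|,|b'|\le\beta$.

Along the orbit of $0$ we have $|t'|\le2\beta$, and the increments of $t_1$ have size at most $C\beta$. By (G), these increments converge to a non-zero limit. So there is a first $q$ such that the first coordinate of $\psi_a^q(0)$ has modulus at least $\nu$. Up to reversing the sign of $t_1$, it equals $\nu+O(\beta)$.

Since $a$ is a $(2k-1)$-chain, Lemma 6.3 turns $a^q$ into a $2k$-chain from $\Pi$ to a plaque $\Pi'$. Its gain is zero, so $\Theta(\Pi')\le M_0$.

By (6.1), there is a chain $a'$ from $\Pi'$ to a plaque $\Pi''$ arbitrarily close to $\Pi$. We take it long, by passing near $\Pi^0$ and then following the first $l$ steps. By fact 3,
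$$\Theta(\Pi)\ge\operatorname{gain}(a')+\Theta(\Pi'')\ge\operatorname{gain}(a')+\Theta(\Pi).$$
Together with fact 1, this shows that $a^q$ and $a'$ are non-expanding loops at $\Pi$.

Up to errors bounded by $C(\beta+|t'|)$, these two loops act on the first coordinate by
$$t_1\mapsto t_1+\nu\qquad\text{and}\qquad t_1\mapsto \zeta\,(t_1-\nu),\quad 0<\zeta\le1.$$
Both send $t'$ to a vector of norm at most $|t'|/2+C\beta$. Consider
$$Y=\{|t_1|\le2\nu,\ |t'|\le\nu/(10C)\}.$$
For small $\beta$, the first loop sends $Y\cap\{t_1\le0\}$ into $\operatorname{int}Y$, and the second does the same with $Y\cap\{t_1\ge0\}$. Again Lemma 6.4 gives a contradiction. ∎

### 6.4. End of the proof

**Lemma 6.6.** *If $k<d$, then (I$_k$) implies (I$_{k+1}$) for a suitable $\rho_{k+1}$.*

*Proof.* By Proposition 6.5 and (3.1), every limit $k$-plaque has a $2k$-chain of gain at least $\gamma$. Cut it at the first time the partial gain reaches $\gamma$. All its non-empty final segments then have $S_{k+1}>0$.

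Finitely many such words serve a neighborhood of the set of limit $k$-plaques. Choose $\rho_{k+1}$ small with respect to the margins of these finitely many coverings.

Take large $m$ and $i$ such that $V_{m,i}$ contains a $k$-disc close to a limit plaque. Since $V_{m,i}$ is open, it contains the strip obtained by thickening this disc in the direction $x_{k+1}$ by some half-width $w>0$.

Iterate the strip by $g_{m,i}$ along the corresponding word. The image contains a strip whose central $k$-disc is a graph over a full plaque, and whose half-width is at least $\min(2w,2\rho_{k+1})$. Indeed, the expansion across the central disc is close to $e^{S_{k+1}}\ge e^\gamma$.

By (T3), the slopes of the strip and of its central disc stay as small as we wish. So the new central disc is again close to a limit plaque, and we can repeat. After finitely many repetitions the half-width exceeds $\rho_{k+1}$. Hence limit $(k+1)$-plaques exist.

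The central $k$-plaque of any limit $(k+1)$-plaque is a limit plaque. Take its chain as above and pull back the last center. By Section 6.1, this gives a single sequence of $(2k+1)$-moves, which is a $(2k+1)$-step for the $(k+1)$-plaque. ∎

Thus (I$_d$) holds. An infinite succession of steps between limit $d$-plaques contains two arbitrarily close plaques, and hence a loop. Lemma 6.4, with $t\in\mathbb R^0$, gives a contradiction; in this case the periodic point is a source. This proves (B) and completes the proof of Theorem 2. ∎

## 7. Proof of Theorem 1 and Corollary 1

### 7.1. Proof of Theorem 1

Let $d=3$. By Theorem 2, it is enough to show that a $C^1$-generic $f$ with finitely many sinks and sources is weakly expanding. We use the following generic properties.

- Periodic orbits are hyperbolic. The number of hyperbolic sinks, which is lower semicontinuous, is constant near $f$.
- A chain recurrence class without a non-trivial dominated splitting lies in the closure of the sinks and sources [ABC1].
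- A class containing a periodic orbit is its homoclinic class [BC].
- Every ergodic measure is a limit of periodic orbits, simultaneously as measures, in the Hausdorff topology, and in Lyapunov exponents [ABC2].

We also use two general results.

- A hyperbolic ergodic measure whose stable and unstable Oseledets spaces form a dominated splitting is a limit of periodic measures contained in its chain recurrence class [C, Proposition 1.4].
- Consider periodic orbits with periods tending to infinity and an invariant plane bundle that is not uniformly dominated along them. Arbitrarily small perturbations of the derivative along some of these orbits give two eigenvalues of the same modulus in this bundle, without changing its Jacobian [BGV].

Perturbations of the derivative are realized by Franks' lemma.

Sources are weakly expanding. Let $\mathcal C$ be a class that is neither a sink nor a source, and let $F$ be the last bundle of its finest dominated splitting. Then $\dim F\le2$.

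Suppose that $F$ does not expand volume uniformly. Some ergodic measure $\mu$ on $\mathcal C$ then satisfies
$$\int\log|\det Df|_F|\,d\mu\le0.$$
We show that an arbitrarily small perturbation creates a new sink near $\mathcal C$, which is a contradiction.

If the largest exponent of $\mu$ is non-positive, we apply Franks' lemma to the approximating periodic orbits. Otherwise $\dim F=2$, and $\mu$ has one positive and one negative exponent in $F$.

In this last case we claim that there are periodic orbits near $\mathcal C$, with periods tending to infinity, which converge to $\mu$ as measures and along which $F$ is not uniformly dominated.

If $F$ is not dominated over the support of $\mu$, the approximating orbits have these properties. If it is dominated there, then $\mathcal C$ is a homoclinic class containing periodic orbits whose measures approach $\mu$. In horseshoes containing such an orbit there are periodic orbits that spend most of their time near it and are arbitrarily dense in $\mathcal C$. Since $F$ is not dominated over $\mathcal C$, the claim follows.

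Along one of these orbits, equalize the moduli of the two eigenvalues in $F$. Their common exponent is at most an arbitrarily small positive number, and the exponent of the remaining direction is negative. A further small scalar contraction produces the sink. ∎

### 7.2. Proof of Corollary 1

Let $g\in\mathcal V$. Every trapping neighborhood of a quasi-attractor meets $W^s(\mathcal P_g,g)$, and so contains an orbit of $\mathcal P_g$. Since $\mathcal P_g$ is finite, the quasi-attractor contains one of these orbits.

For each neighborhood of $\mathcal P_g$ and each $n$, the points with an iterate in that neighborhood after time $n$ form an open and dense set. Hence the $\omega$-limit set of a generic point meets $\mathcal P_g$. It is therefore contained in the chain recurrence class of an orbit of $\mathcal P_g$. ∎

## References

[ABC1] F. Abdenur, C. Bonatti, S. Crovisier, *Global dominated splittings and the $C^1$ Newhouse phenomenon*, Proc. Amer. Math. Soc. 134 (2006).

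[ABC2] F. Abdenur, C. Bonatti, S. Crovisier, *Nonuniform hyperbolicity for $C^1$-generic diffeomorphisms*, Israel J. Math. 183 (2011).

[BC] C. Bonatti, S. Crovisier, *Récurrence et généricité*, Invent. Math. 158 (2004).

[BD] C. Bonatti, L. J. Díaz, *Robust heterodimensional cycles and $C^1$-generic dynamics*, J. Inst. Math. Jussieu 7 (2008).

[BDK] C. Bonatti, L. J. Díaz, S. Kiriki, *Stabilization of heterodimensional cycles*, Nonlinearity 25 (2012).

[BDP] C. Bonatti, L. J. Díaz, E. Pujals, *A $C^1$-generic dichotomy for diffeomorphisms: weak forms of hyperbolicity or infinitely many sinks or sources*, Ann. of Math. 158 (2003).

[BGV] C. Bonatti, N. Gourmelon, T. Vivier, *Perturbations of the derivative along periodic orbits*, Ergodic Theory Dynam. Systems 26 (2006).

[C] S. Crovisier, *Partial hyperbolicity far from homoclinic bifurcations*, Adv. Math. 226 (2011).

[CP] S. Crovisier, R. Potrie, *Robust transitivity versus trapping regions for partially hyperbolic diffeomorphisms*, arXiv:2607.04496.

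[CPS] S. Crovisier, R. Potrie, M. Sambarino, *Finiteness of partially hyperbolic attractors with one-dimensional center*, Ann. Sci. Éc. Norm. Supér. 53 (2020).

[DW] D. Dolgopyat, A. Wilkinson, *Stable accessibility is $C^1$ dense*, Astérisque 287 (2003).

[EL] P. Erdős, L. Lovász, *Problems and results on 3-chromatic hypergraphs and some related questions*, in Infinite and Finite Sets, North-Holland (1975).

[LT] D. Li, D. Turaev, *Persistence of heterodimensional cycles*, Invent. Math. 236 (2024).

[M] V. M. Millionshchikov, *Systems with integral separateness are everywhere dense in the set of all linear systems of differential equations*, Differ. Uravn. 5 (1969).

[P] J. Palis, *Open questions leading to a global perspective in dynamics*, Nonlinearity 21 (2008).

[TS] D. Turaev, L. Shilnikov, *An example of a wild strange attractor*, Sb. Math. 189 (1998).

[Y1] Y. Yomdin, *A quantitative version of the Kupka–Smale theorem*, Ergodic Theory Dynam. Systems 5 (1985).

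[Y2] Y. Yomdin, *Volume growth and entropy*, Israel J. Math. 57 (1987).
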